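\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\Rey}{\mathsf{Re}}\newcommand{\We}{\mathsf{We}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ds}{\,\mathrm ds}\newcommand{\dxi}{\,\mathrm d\xi}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}\newcommand{\fn}{\mathfrak n}

\title[Nonlinear stability of viscoelastic Couette flow]{Nonlinear stability of
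viscoelastic Couette flow at arbitrary Weissenberg and Reynolds numbers on an
unbounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Prompted by the question of whether elasticity alone can destabilize a parallel
shear flow, we study plane Couette flow on $\T\times\R\times\T$ for the Oldroyd-B
and upper-convected Maxwell models and, more generally, for Lodge liquids with
exponentially fading memory. For all Weissenberg and Reynolds numbers, with or
without solvent viscosity, we prove that small three-dimensional perturbations
exist globally and remain small. Their admissible size depends polynomially on the
parameters. We further show that the perturbations of the velocity gradient and of
the stress decay like $t^{-1/2}$, while the flow becomes parallel exponentially fast.
\end{abstract}
\maketitle

\section{Introduction}
Polymer solutions can flow chaotically even when inertia is negligible \cite{GrSt}.
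The relevant parameter is the Weissenberg number $\We$, the product of the shear
rate and the relaxation time. For flows with straight streamlines, experiments and
amplitude expansions suggest that the transition needs a disturbance of finite size
\cite{MvS,Pan}. This picture presupposes that the laminar flow is nonlinearly stable
for every $\We$. A proof is hard to come by. The shear feeds energy into a
perturbation at a rate of order one, whereas relaxation removes it at the rate
$1/\We$, and the classical energy method is known to fail \cite{DES}.

We prove nonlinear stability for plane Couette flow $v=x_2e_1$ of the Oldroyd-B fluid,
\begin{equation}\label{OB}
\begin{cases}
\Rey\,(\partial_tv+v\cdot\nabla v)+\nabla p=\beta\Delta v+\dfrac{1-\beta}{\We}\dv c,
\qquad \dv v=0,\\[2mm]
\partial_tc+v\cdot\nabla c-(\nabla v)c-c(\nabla v)^T=\dfrac1{\We}(I-c),
\end{cases}
\end{equation}
for all $\Rey>0$, $\We>0$ and $0\le\beta<1$. The case $\beta=0$ is the
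upper-convected Maxwell fluid, in which the only dissipation comes from memory. We
work on $\T\times\R\times\T$, the usual setting for the stability threshold of
Newtonian Couette flow \cite{BGM,WZ}. A channel with no-slip walls is not covered.

The method comes from the analysis of nonlinear sound waves with memory by Nikoli\'c
and Said-Houari \cite{NS}. They use the history variable of Dafermos \cite{Daf},
which is damped when the kernel decays exponentially, and add cross terms to the
energy so that this damping reaches the other unknowns. The resulting Lyapunov
functional absorbs the nonlinearity without Poincar\'e's inequality, and decay rates
are derived afterwards. We apply this scheme to the history of the deformation
gradient. The additional difficulty is the energy supplied by the shear. We split it
into a part that is small in an anisotropic norm and a part whose time integral
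grows only logarithmically along each sheared frequency. The second part is removed
by a scalar Fourier weight that is compatible with the quasilinear terms.

Section~\ref{S:model} describes the models and earlier results.
Section~\ref{S:prelim} introduces the history variable and two commutator bounds.
The energy estimates are derived in Section~\ref{S:energy}, and
Section~\ref{S:approx} deals with approximate solutions and uniqueness. Stability is
proved in Section~\ref{S:global}, and decay in Section~\ref{S:decay}.

The main results are Theorem~\ref{T:Lodge} for Lodge liquids, Theorem~\ref{T:OB} for
system \eqref{OB}, and the decay estimates of Theorem~\ref{T:decay}.

\section{Problem setting and modeling}\label{S:model}
Let $\Omega=\T\times\R\times\T$ with $\T=\R/2\pi\Z$. We write
$(\nabla v)_{ik}=\partial_kv_i$ and $(\dv c)_i=\sum_k\partial_kc_{ik}$. In a Lodge
liquid \cite{Lodge,RHN}, the stress is determined by the deformation gradient
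$F=F(t,x,s)$ between the times $t-s$ and $t$:
\begin{equation}\label{Lodge}
\begin{cases}
\rho(\partial_tv+v\cdot\nabla v)+\nabla p=\nu\Delta v+\dv\displaystyle\int_0^\infty g(s)FF^T\ds,
\qquad\dv v=0,\\[2mm]
(\partial_t+\partial_s+v\cdot\nabla)F=(\nabla v)F,\qquad F|_{s=0}=I.
\end{cases}
\end{equation}
Here $\rho$ is the density, $\nu$ the solvent viscosity and $g$ the memory kernel.
Treating the age $s$ as an independent variable is customary; see, e.g.,
\cite{Chupin}. If
\begin{equation}\label{OBkernel}
\rho=\Rey,\quad \nu=\beta,\quad g(s)=\frac{1-\beta}{\We^2}e^{-s/\We},\qquad
c=\frac{\We}{1-\beta}\int_0^\infty g\,FF^T\ds,
\end{equation}
then an integration by parts in $s$ shows that $(v,c)$ solves \eqref{OB}.

Set $B=e_1e_2^T$, so that $B^2=0$. Plane Couette flow is the steady solution
\[
\bar v=Bx,\qquad \bar F(s)=I+sB,\qquad \bar c=I+\We\,(B+B^T)+2\We^2BB^T.
\]
The upper $2\times2$ block of $\bar c$ has determinant $1+\We^2$ and trace
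$2+2\We^2$. Hence $\bar c\ge\frac12I$.

\subsection{Memory kernel}
We measure all parameters by a single number $P$, which may be arbitrarily large.
\begin{assumption}\label{A}
For some $P\ge2$, the following conditions hold:
\begin{enumerate}
\item[(G1)] $g\in C^1([0,\infty))$ is positive and $P^{-1}\le\int_0^\infty g\ds\le P$;
\item[(G2)] $P^{-1}g\le-g'\le Pg$;
\item[(G3)] $0<\rho\le P$, $\ 0\le\nu\le P$, and $\rho+\nu\ge P^{-1}$.
\end{enumerate}
\end{assumption}
Every finite sum of decaying exponentials with positive coefficients is admissible.
For \eqref{OBkernel} we may take
\begin{equation}\label{POB}
P=2+\Rey+\frac1{\Rey+\beta}+\frac1{\We}+\frac{\We}{1-\beta},
\end{equation}
which stays bounded as $\Rey\to0$ if $\beta>0$. Since $g(0)=-\int_0^\infty g'\ds$,
conditions (G1) and (G2) give
\begin{equation}\label{gbounds}
P^{-2}e^{-Ps}\le g(s)\le P^2e^{-s/P}.
\end{equation}

\subsection{Previous work}
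For the Maxwell fluid between two walls and without inertia, the spectrum of the
linearized problem was found by Gorodtsov and Leonov \cite{GL}, and Renardy \cite{R92}
gave a rigorous stability proof for the linearization. With inertia or solvent
viscosity, the evidence for linear stability is mainly numerical \cite{RR,WRR}.
Linear perturbations can grow strongly before they decay \cite{JK}. We refer to
\cite{RT} for a survey.

The nonlinear results are more restrictive. Global smooth solutions near the rest
state are classical \cite{Kim,GS1}. Guillop\'e and Saut \cite{GS2} treat the
stability of shear flows under one-dimensional perturbations. A thermodynamic
Lyapunov functional gives stability of steady flows of the related Giesekus fluid
when $\We$ and $\Rey$ are small \cite{DPT}. Doering, Eckhardt and Schumacher
\cite{DES} showed that the energy method fails for \eqref{OB} at arbitrarily low
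Reynolds numbers. We know of no earlier proof of nonlinear stability under
multidimensional perturbations for arbitrary $\We$, even in two dimensions with
$\beta>0$.

Several of our tools are borrowed from Newtonian flows. Sheared frequencies go back
to Kelvin \cite{Kelvin}, and weighting velocity components differently is a classical
way to handle the lift-up effect \cite{Joseph}. Fourier weights that pay for
transient growth are used in \cite{Zil,BGM}. The cross term in our functional is a
compensating function in the sense of \cite{SK}.

\section{Theoretical preliminaries and notation}\label{S:prelim}
\subsection{The history framework}
We write $v=Bx+u$ and introduce the history variable $\eta=F-\bar F$. Let $\eta_j$
and $\bar F_j$ denote the columns of $\eta$ and $\bar F$, and set
\[
d_j=\dv\eta_j,\qquad D_t=\partial_t+x_2\partial_1 .
\]
Repeated indices are summed, and integrals in $s$ are over $(0,\infty)$. System
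\eqref{Lodge} becomes
\begin{equation}\label{sys}
\begin{cases}
\rho(D_tu+Bu)+\nabla p=\nu\Delta u+\displaystyle\int g\,(\bar F_j\cdot\nabla\eta_j+\bar F_jd_j)\ds+f,
\qquad\dv u=0,\\[2mm]
(D_t+\partial_s)\eta_j=B\eta_j+\bar F_j\cdot\nabla u+h_j,\qquad \eta|_{s=0}=0,
\end{cases}
\end{equation}
with data $(u_0,\eta_0)$ and with
\begin{equation}\label{fh}
f=\dv\int g\,\eta\eta^T\ds-\rho\,u\cdot\nabla u,\qquad
h_j=\eta_j\cdot\nabla u-u\cdot\nabla\eta_j .
\end{equation}
Taking the divergence of the second equation in \eqref{sys} gives
$(D_t+\partial_s)d_j=\dv h_j$. Moreover,
\begin{equation}\label{divfh}
\begin{aligned}
\dv h_j&=-u\cdot\nabla d_j,\\
\dv f&=\int g\,(\partial_i\eta_{kj}\partial_k\eta_{ij}+2\eta_j\cdot\nabla d_j+d_jd_j)\ds
-\rho\,\partial_iu_k\partial_ku_i .
\end{aligned}
\end{equation}
A history generated by an incompressible flow has $d=0$. We allow $d\ne0$ in order to
reach arbitrary initial stresses in \eqref{OB}.

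The equation for $\eta$ is understood in integrated form along the lines
$t-s=\mathrm{const}$, in the coordinates $(x_1-tx_2,x_2,x_3)$, where $D_t$ becomes
$\partial_t$. No regularity in $s$ is then needed. If
$(\partial_t+\partial_s)\varphi=\psi$ and $\varphi|_{s=0}=0$ in this sense, then
\begin{equation}\label{char}
\frac{\mathrm d}{\mathrm dt}\int g\varphi\ds=\int g'\varphi\ds+\int g\psi\ds .
\end{equation}

\subsection{Functional spaces}
Let $\|\cdot\|_n$ be the norm of $H^n=H^n(\Omega)$, and let $H^n_g$ be the space with norm
$\|\eta\|_{n,g}^2=\int g\|\eta(s)\|_n^2\ds$. The energy and the dissipation are
\begin{equation}\label{EG}
\cE_n=\rho\|u\|_n^2+\|\eta\|_{n,g}^2+\|d\|_{n,g}^2,\qquad
\cG_n=\|\nabla u\|_{n-1}^2+\|\eta\|_{n,g}^2+\|d\|_{n,g}^2 .
\end{equation}
By a \emph{solution} we mean a pair $(u,\eta)\in C([0,\infty);L^2\times H^0_g)$ that
satisfies \eqref{sys}--\eqref{fh}, with $u\in L^\infty_{\rm loc}([0,\infty);H^3)$ and
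$\eta,d\in L^\infty_{\rm loc}([0,\infty);H^2_g)$.

\subsection{Notation}
We fix an integer $N\ge3$. We write $X\lesssim X'$ if $X\le P^\gamma X'$ with $\gamma$
depending only on $N$. Frequencies range over $\Xi=\Z\times\R\times\Z$, and
$\jp\xi=(1+|\xi|^2)^{1/2}$. By $\varphi_{\ne}$ we denote $\varphi$ minus its mean in
$(x_1,x_3)$. We often use that
\begin{equation}\label{low}
\xi\in\Xi,\ 0<|\xi|<1\quad\Longrightarrow\quad \xi=\xi_2e_2\ \text{ and }\ \hat u_2(\xi)=0 .
\end{equation}

\subsection{Auxiliary inequalities}
Since $\jp\xi^{-4}\in L^1(\Xi)$, we have $\|\hat\varphi\|_{L^1}\le C\|\varphi\|_2$, and
$H^n$ is an algebra for $n\ge2$. The next lemma contains two commutator bounds of
standard type. It is important that $u$ and $\psi$ enter them only through their
gradients.

\begin{lemma}\label{L:comm}
Let $3\le n\le N$. Let $A:\R^3\to\R$ be even and locally Lipschitz, with
$|A|\lesssim\jp\xi^{2n}$ and $|\nabla A|\lesssim\jp\xi^{2n-1}$. Set
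$\jp{\varphi,\psi}_A=\int_\Xi A\hat\varphi\overline{\hat\psi}\dxi$. For smooth real
functions $\varphi,\psi$ and real vector fields $u,b$ with $\dv u=0$,
\begin{align}
|\jp{u\cdot\nabla\varphi,\varphi}_A|&\lesssim
\|\nabla u\|_{n-1}\|\nabla\varphi\|_{n-1}\|\varphi\|_n,\label{c1}\\
|\jp{\dv(b\varphi),\psi}_A+\jp{b\cdot\nabla\psi,\varphi}_A|&\lesssim
(\|b\|_n+\|\dv b\|_n)\|\varphi\|_n\|\nabla\psi\|_{n-1}.\label{c2}
\end{align}
\end{lemma}
\begin{proof}
Both expressions are integrals over $\xi+\xi'+\xi''=0$. On this set, since $A$ is even,
\[
|A(\xi')-A(\xi'')|\lesssim|\xi|\max(\jp{\xi'},\jp{\xi''})^{2n-1}.
\]
In \eqref{c1} we symmetrize in $\xi',\xi''$, using
$\hat u(\xi)\cdot\xi'=-\hat u(\xi)\cdot\xi''$. Up to a constant, the integrand becomes
$(\hat u(\xi)\cdot\xi')(A(\xi'')-A(\xi'))\hat\varphi(\xi')\hat\varphi(\xi'')$. By
symmetry we may assume $|\xi'|\le|\xi''|$, and then it is
\[
\lesssim|\xi||\hat u(\xi)|\ |\xi'||\hat\varphi(\xi')|\
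\jp{\xi''}^n|\hat\varphi(\xi'')|\,\big(\jp\xi^{n-1}+\jp{\xi'}^{n-1}\big).
\]
Young's convolution inequality gives \eqref{c1}.

In \eqref{c2} the integrand is a constant times
$(\hat b(\xi)\cdot\xi'')(A(\xi')-A(\xi''))\hat\varphi(\xi')\hat\psi(\xi'')$. Where
$\jp{\xi''}\le4\jp{\xi'}$, it is
\[
\lesssim|\xi||\hat b(\xi)|\ \jp{\xi'}^n|\hat\varphi(\xi')|\
|\xi''||\hat\psi(\xi'')|\,\big(\jp\xi^{n-1}+\jp{\xi''}^{n-1}\big).
\]
Elsewhere $\jp\xi$, $\jp{\xi''}$ and $|\xi''|$ are comparable, and
$|\hat b\cdot\xi''|\le|\widehat{\dv b}|+|\xi'||\hat b|$. There the integrand is
\[
\lesssim\jp\xi^n\big(|\widehat{\dv b}(\xi)|+|\hat b(\xi)|\big)\
\jp{\xi'}|\hat\varphi(\xi')|\ |\xi''|\jp{\xi''}^{n-1}|\hat\psi(\xi'')|.
\]
Young's inequality again concludes the proof.
\end{proof}

\section{A priori energy estimates}\label{S:energy}
In this section the unknowns have bounded spectrum on bounded time intervals, as do
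the approximations of Section~\ref{S:approx}. Until Section~\ref{SS:nonlinear}, we
regard \eqref{sys} as a linear system with arbitrary sources $f$ and $h$. Our aim is
an inequality of the form $\cL'+\delta\cD\lesssim\cE_N^{1/2}\cG_N$, where $\cL$ is
equivalent to $\cE_N$ and $\cD$ controls $\cG_N$.

\subsection{Functional setting}
In Sections 4.1--4.3 we work on the Fourier side and omit the hats. The operator
$D_t$ becomes the derivative along the lines
\[
\xi(t)=\xi-t\xi_1e_2,
\]
which we denote by a dot. Put
\[
\lambda=\frac{|\xi_1|}{\jp\xi},\qquad \omega=\frac{|\xi|^2}{\jp\xi^2},\qquad
\Pi=I-\frac{\xi\xi^T}{|\xi|^2},\qquad w=\bar F(s)^T\xi=\xi+s\xi_1e_2 .
\]
Note that $\dot w+\partial_sw=0$ and $|\xi|/(1+s)\le|w|\le(1+s)|\xi|$. Differentiating
$\xi\cdot u=0$ gives $\xi\cdot\dot u=\xi_1u_2$, which determines the pressure. We obtain
\begin{equation}\label{modes}
\begin{cases}
\rho\dot u=\rho Lu-\nu|\xi|^2u+Y+r+\Pi f,\\
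\dot\eta_j+\partial_s\eta_j=B\eta_j+iw_ju+h_j,\\
\dot d_j+\partial_sd_j=i\xi\cdot h_j,
\end{cases}
\end{equation}
where
\[
Lu=-Bu+\frac{2\xi_1u_2}{|\xi|^2}\,\xi,\qquad Y=\int g\,iw_j\eta_j\ds,\qquad
r=\Pi\int g\,\bar F_jd_j\ds-(I-\Pi)Y .
\]

For $\Lambda\ge1$ we equip $\mathbb C^3$ with the product
$(a,b)_\Lambda=a_1\bar b_1+\Lambda^2a_2\bar b_2+a_3\bar b_3$ and the corresponding
norm $|\cdot|_\Lambda$. We set
\[
[\eta]^2=\sum_j\int g|\eta_j|_\Lambda^2\ds,\qquad [d]^2=\sum_j\int g|d_j|^2\ds,
\]
and define $[h]$ like $[\eta]$. Since $\xi_1$ is an integer,
$2|\xi_1|/|\xi|\le3\lambda$. Together with $|\xi|_\Lambda\le\Lambda|\xi|$, this yields
\begin{equation}\label{shear}
|Ba|_\Lambda\le\Lambda^{-1}|a|_\Lambda,\qquad
|La|_\Lambda\le(\Lambda^{-1}+3\lambda)|a|_\Lambda .
\end{equation}
Moreover, $Lu=0$ for $|\xi|<1$ by \eqref{low}.

Applying \eqref{char} to $w_j\eta_j$, we find
\[
\dot Y=-qu+Z+BY+\int g'\,iw_j\eta_j\ds,\qquad q=\int g|w|^2\ds,\quad Z=\int g\,iw_jh_j\ds .
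\]
By \eqref{gbounds}, $\int g(1+s)^2\ds\le5P^5$ and $\int g(1+s)^{-2}\ds\ge P^{-3}/7$.
Also, $\xi\cdot Y=\int g\,w_jd_j\ds$. With $Q=P^6$, the Cauchy--Schwarz inequality and
(G2) therefore give
\begin{equation}\label{Qb}
\begin{gathered}
|Y|_\Lambda\le Q|\xi|[\eta],\qquad |\dot Y+qu-Z|_\Lambda\le Q|\xi|[\eta],\qquad
|Z|_\Lambda\le Q|\xi|[h],\\
q\ge|\xi|^2/Q,\qquad |r|\le Q[d].
\end{gathered}
\end{equation}
These constants do not depend on $\Lambda$.

\subsection{Estimates at a single frequency}
We introduce an energy, a cross term and a dissipation:
\[
\fe=\rho|u|_\Lambda^2+[\eta]^2,\qquad
\fk=\frac{\rho}{\jp\xi^2}\Re(u,Y)_\Lambda,\qquad
\fd=\nu|\xi|^2|u|_\Lambda^2+\rho\omega|u|_\Lambda^2+[\eta]^2 .
\]
By (G3),
\begin{equation}\label{dlow}
\min(1,|\xi|^2)\,|u|_\Lambda^2\le2P\fd,\qquad \min(1,|\xi|^2)\,\fe\le2\fd .
\end{equation}
The sources enter through
\begin{align*}
\fn_1&=2\Re(\Pi f,u)_\Lambda+2\Re\int g\,(h_j,\eta_j)_\Lambda\ds,\\
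\fn_2&=\jp\xi^{-2}\,\Re\big\{(\Pi f,Y)_\Lambda+\rho(u,Z)_\Lambda\big\},\qquad
\fn_3=2\Re\int g\,(i\xi\cdot h_j)\bar d_j\ds .
\end{align*}

\begin{lemma}\label{L:e}
It holds that
\begin{align}
\dot\fe+2\nu|\xi|^2|u|_\Lambda^2+P^{-1}[\eta]^2
&\le6\lambda\fe+4\Lambda^{-1}\fd+2|(r,u)_\Lambda|+\fn_1,\label{e}\\
([d]^2)\dot{}+P^{-1}[d]^2&\le\fn_3.\label{d}
\end{align}
\end{lemma}
\begin{proof}
We test the first two equations in \eqref{modes} with $u$ and $g\eta_j$ in the product
$(\cdot,\cdot)_\Lambda$. The coupling terms cancel, because
$\Re(iw_j\eta_j,u)_\Lambda+\Re(iw_ju,\eta_j)_\Lambda=0$. By \eqref{char} and (G2),
transport in $s$ contributes $\sum_j\int g'|\eta_j|^2_\Lambda\ds\le-P^{-1}[\eta]^2$. By
\eqref{shear}, the terms containing $L$ and $B$ are at most
\[
6\lambda\rho|u|_\Lambda^2+2\Lambda^{-1}\big(\rho|u|_\Lambda^2\mathbf 1_{|\xi|\ge1}+[\eta]^2\big)
\le6\lambda\fe+4\Lambda^{-1}\fd .
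\]
This proves \eqref{e}. Testing the third equation with $gd_j$ gives \eqref{d}.
\end{proof}

If $\nu=0$, estimate \eqref{e} does not damp the velocity. The cross term does.

\begin{lemma}\label{L:k}
It holds that $|\fk|\le Q^2\fe/2$ and
\begin{equation}\label{k}
\dot\fk+\frac{\rho\omega}{2Q}|u|_\Lambda^2\le
\nu|\xi|^2|u|_\Lambda^2+Q^4[\eta]^2+\Lambda^2Q^2[d]^2+\fn_2 .
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from \eqref{Qb} and $\rho\le P$. Next,
\[
\dot\fk=\jp\xi^{-2}\Re\big\{(\rho Lu-\nu|\xi|^2u+Y+r+\Pi f,Y)_\Lambda+\rho(u,\dot Y)_\Lambda\big\}
+2\xi_1\xi_2\jp\xi^{-2}\fk .
\]
The part $-qu$ of $\dot Y$ contributes at most $-\rho\omega|u|_\Lambda^2/Q$. The terms with
$\Pi f$ and $Z$ form $\fn_2$. Since $|Lu|_\Lambda\le4|u|_\Lambda$, the other terms
containing $\rho$, including the last one, add up to at most
\[
6Q\rho\,\omega^{1/2}|u|_\Lambda[\eta]\le\frac{\rho\omega}{2Q}|u|_\Lambda^2+18PQ^3[\eta]^2 .
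\]
The viscous term is at most
$\nu Q|\xi||u|_\Lambda[\eta]\le\nu|\xi|^2|u|_\Lambda^2+PQ^2[\eta]^2$. Finally,
\[
\jp\xi^{-2}|(Y+r,Y)_\Lambda|\le2Q^2[\eta]^2+\Lambda^2Q^2[d]^2 .
\]
As $Q\ge32P$, the coefficients of $[\eta]^2$ sum to at most $Q^4$.
\end{proof}

We now fix
\[
\kappa=Q^{-5},\qquad\delta=\tfrac18Q^{-6},\qquad\Lambda=Q^8,\qquad
\Theta=2P\Lambda^2(1+2PQ^2/\delta),
\]
and define
\[
\ell=\fe+\kappa\fk+\Theta[d]^2,\qquad\fd_*=\fd+\Theta[d]^2,\qquad
\fn=\fn_1+\kappa\fn_2+\Theta\fn_3 .
\]
Since $\kappa|\fk|\le\fe/2$, we have by \eqref{dlow}
\begin{equation}\label{ld}
\tfrac12\fe+\Theta[d]^2\le\ell\le\tfrac32\fe+\Theta[d]^2,\qquad
\min(1,|\xi|^2)\,\ell\le3\fd_* .
\end{equation}

\begin{proposition}\label{P:mode}
Along almost every sheared frequency,
\begin{equation}\label{mode}
\dot\ell+2\delta\fd_*\le12\lambda\ell+\fn .
\end{equation}
\end{proposition}
\begin{proof}
Adding \eqref{e} and $\kappa$ times \eqref{k}, we get
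\[
(\fe+\kappa\fk)\dot{}+4\delta\fd\le6\lambda\fe+4\Lambda^{-1}\fd+2|(r,u)_\Lambda|
+\Lambda^2[d]^2+\fn_1+\kappa\fn_2 .
\]
For $|\xi|\ge1$, estimates \eqref{Qb} and \eqref{dlow} give
\[
2|(r,u)_\Lambda|\le2\Lambda Q[d](2P\fd)^{1/2}\le\delta\fd+2P\Lambda^2Q^2\delta^{-1}[d]^2 .
\]
For $|\xi|<1$ we use \eqref{low}. There $u_2=0$ and $d_j=i\xi_2\eta_{2j}$, so that
$[d]\le\Lambda^{-1}|\xi|[\eta]$ and
\[
2|(r,u)_\Lambda|\le2|r||u|\le2Q\Lambda^{-1}|\xi||u|_\Lambda[\eta]
\le2Q(2P)^{1/2}\Lambda^{-1}\fd .
\]
Our choice of $\Lambda$ ensures that $(4+2Q(2P)^{1/2})\Lambda^{-1}\le\delta$. Hence
\[
(\fe+\kappa\fk)\dot{}+2\delta\fd\le6\lambda\fe+\frac{\Theta}{2P}[d]^2+\fn_1+\kappa\fn_2 .
\]
It remains to add $\Theta$ times \eqref{d} and to use $1/(2P)\ge2\delta$ and $\fe\le2\ell$.
\end{proof}

\subsection{The Lyapunov functional}
The coefficient $12\lambda$ in \eqref{mode} can be far larger than $\delta$. However,
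its integral along a sheared frequency grows only logarithmically, with a constant
that is independent of $P$. This allows us to remove it with a weight of polynomial size.

\begin{lemma}\label{L:weight}
For $3\le n\le N$ there is an even, locally Lipschitz function $A_n$ on $\R^3$ such that
\begin{equation}\label{A1}
\jp\xi^{2n}\le A_n\lesssim\jp\xi^{2n},\qquad|\nabla A_n|\lesssim\jp\xi^{2n-1},\qquad
\dot A_n\le\big(\tfrac\delta3\mathbf 1_{\xi_1\ne0}-12\lambda\big)A_n .
\end{equation}
\end{lemma}
\begin{proof}
Let $K=2n+12$ and $\epsilon=\delta/3$. We set $A_n=\jp\xi^{2n}a(\xi)$, where
\[
a(\xi)=\int_0^\infty\epsilon e^{-\epsilon t}e^{KI(t,\xi)}\,\mathrm dt,\qquad
I(t,\xi)=\int_0^t\lambda(\xi(\tau))\,\mathrm d\tau .
\]
If $\xi_1=0$, then $a=1$ and $\dot A_n=0$. Otherwise
$\lambda(\xi(\tau))\le(1+(\tau-\xi_2/\xi_1)^2)^{-1/2}$, and so
\[
0\le I(t,\xi)\le2\operatorname{arsinh}(t/2)\le2\log(1+t).
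\]
The map $\xi\mapsto\xi(\tau)$ and its inverse have norm at most $1+\tau$, and
$|\nabla\lambda|\le2/\jp\xi$ almost everywhere. Thus $|\nabla_\xi I|\le2(1+t)^3/\jp\xi$.
It follows that $a\ge1$ and
\[
a+\jp\xi|\nabla a|\le C_N\int_0^\infty\epsilon e^{-\epsilon t}(1+t)^{2K+3}\,\mathrm dt\lesssim1 .
\]
Differentiating along $\xi(t)$ gives $\dot a=(\epsilon-K\lambda)a-\epsilon$. Since
$(\jp\xi^{2n})\dot{}\le2n\lambda\jp\xi^{2n}$, the last bound in \eqref{A1} follows.
\end{proof}

We define
\[
\cL_n=\int_\Xi A_n\ell\dxi,\qquad\cD_n=\int_\Xi A_n\fd_*\dxi,\qquad
\cR_n=\int_\Xi A_n\fn\dxi .
\]
\begin{proposition}\label{P:lyap}
For $3\le n\le N$ we have $\cE_n\lesssim\cL_n\lesssim\cE_n$, $\cG_n\lesssim\cD_n$, and
\begin{equation}\label{lyap}
\cL_n'+\delta\cD_n\le\cR_n .
\end{equation}
Inequality \eqref{lyap} also holds when all three integrals are restricted to $|\xi|\ge1$.
\end{proposition}
\begin{proof}
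The first claims follow from \eqref{dlow}, \eqref{ld} and \eqref{A1}. If $\xi_1\neq0$, then
$|\xi|\ge1$ and $\ell\le3\fd_*$. Hence \eqref{mode} and \eqref{A1} give
$(A_n\ell)\dot{}+\delta A_n\fd_*\le A_n\fn$. We integrate this inequality, noting that
$\xi\mapsto\xi(t)$ preserves the measure on $\Xi$ and the set $\{|\xi|\ge1\}$.
\end{proof}

\subsection{Estimates of the nonlinear terms}\label{SS:nonlinear}
\begin{lemma}\label{L:nonlin}
If $f$ and $h$ are given by \eqref{fh}, then $|\cR_N|\lesssim\cE_N^{1/2}\cG_N$.
\end{lemma}
\begin{proof}
We drop the index $N$ from $A$, $\cE$ and $\cG$. We repeatedly use that
$\rho\|u\|_N\lesssim\cE^{1/2}$, and that $\|\eta\|_{N,g}$ and $\|d\|_{N,g}$ are bounded by
both $\cE^{1/2}$ and $\cG^{1/2}$.

\emph{The pressure.} In $\fn_1$ we write $\Pi\hat f=\hat f-(I-\Pi)\hat f$. The vector
$(I-\Pi)\hat f$ is parallel to $\xi$ and $\xi\cdot\hat u=0$. Hence
\[
|((I-\Pi)\hat f,\hat u)_\Lambda|\le\Lambda^2|\xi|^{-1}|\widehat{\dv f}|\,|\hat u_2| ,
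\]
and the right-hand side vanishes for $|\xi|<1$ by \eqref{low}. By \eqref{divfh},
$\|\dv f\|_{N-1}\lesssim\cE^{1/2}\cG^{1/2}$. This term therefore contributes
$\lesssim\|\dv f\|_{N-1}\|\nabla u\|_{N-1}\lesssim\cE^{1/2}\cG$.

\emph{The principal terms.} The rest of $\int A\fn_1\dxi$ is a linear combination, with
coefficients $2$ and $2\Lambda^2$, of the following expressions with $i,j$ fixed:
\begin{gather*}
\int g\,\big\{\jp{\dv(\eta_j\eta_{ij}),u_i}_A+\jp{\eta_j\cdot\nabla u_i,\eta_{ij}}_A\big\}\ds,\\
-\rho\jp{u\cdot\nabla u_i,u_i}_A,\qquad-\int g\,\jp{u\cdot\nabla\eta_{ij},\eta_{ij}}_A\ds .
\end{gather*}
The first is $\lesssim\cE^{1/2}\cG$ by \eqref{c2} and the Cauchy--Schwarz inequality in $s$.
The other two obey the same bound by \eqref{c1}. So does
$\int A\fn_3\dxi=-2\int g\jp{u\cdot\nabla d_j,d_j}_A\ds$.

\emph{The cross term.} The factor $\jp\xi^{-2}$ gains a derivative. By \eqref{Qb},
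\[
\int A|\fn_2|\dxi\lesssim\|f\|_{N-1}\|\eta\|_{N,g}+\rho\|\nabla u\|_{N-1}\|h\|_{N-1,g}.
\]
Since $\|f\|_{N-1}\lesssim\cE^{1/2}\cG^{1/2}$ and
$\|h\|_{N-1,g}\lesssim\|u\|_N\|\eta\|_{N,g}$, this is also $\lesssim\cE^{1/2}\cG$.
\end{proof}

\section{Approximate solutions and uniqueness}\label{S:approx}
\subsection{The truncated problem}
Let $J_R(t)$ be the Fourier multiplier with symbol $\mathbf 1_{\{|\xi+t\xi_1e_2|\le R\}}$.
It commutes with $D_t$ and with spatial derivatives. The truncated problem is
\eqref{sys} with the sources $J_Rf$, $J_Rh$, where $f,h$ are given by \eqref{fh}, and with
the data $J_R(0)(u_0,\eta_0)$.

We eliminate the pressure as in \eqref{modes}; the resulting equation preserves
$\dv u=0$. In the coordinates $(x_1-tx_2,x_2,x_3)$, the unknowns have spectrum in a
fixed ball. On the corresponding closed subspace of $L^2\times H^0_g$, the problem is a
locally Lipschitz perturbation of the semigroup that translates $\eta$ to the right in
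$s$. This semigroup is contractive because $g$ decreases. The contraction principle
thus gives a unique solution $(u^R,\eta^R)$, which can be continued as long as its norm
stays bounded.

All estimates of Section~\ref{S:energy} apply to it. Indeed, in $\fn$ the sources are
paired with functions in the range of $J_R$, so that $J_R$ drops out.

\subsection{Differences of solutions}
\begin{proposition}\label{P:diff}
\textup{(i)} A solution with $\cE_3\in L^\infty_{\rm loc}([0,\infty))$ is the only solution
with its initial data.

\textup{(ii)} Let $\cE_N(0)<\infty$. If the truncated solutions are global and their
energies $\cE_N$ are bounded uniformly in $R$ and $t$, then they converge to a solution
in $C([0,T];L^2\times H^0_g)$ for every $T$.
\end{proposition}
\begin{proof}
Constants in this proof may depend on $\rho$, $P$, $T$ and the assumed bounds. Let
$(u,\eta)$ be the solution in (i), and let $(u^*,\eta^*)$ be any other. Set $U=u^*-u$,
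$X=\eta^*-\eta$, $V=d^*-d$, and $y=\rho\|U\|_0^2+\|X\|_{0,g}^2+\|V\|_{0,g}^2$. The
differences of the sources in the equations for $u$, $\eta_j$ and $d_j$ are
\begin{gather*}
\int g\,(\eta^*_j\cdot\nabla X_j+X_j\cdot\nabla\eta_j+\eta_j^*V_j+X_jd_j)\ds
-\rho(u^*\cdot\nabla U+U\cdot\nabla u),\\
\eta_j^*\cdot\nabla U+X_j\cdot\nabla u-u^*\cdot\nabla X_j-U\cdot\nabla\eta_j,\qquad
-u^*\cdot\nabla V_j-U\cdot\nabla d_j .
\end{gather*}
We test in $L^2$ with $U$, $gX_j$ and $gV_j$. The pressure and the transport by $u^*$
disappear. The terms with $\bar F_j\cdot\nabla$ cancel, and those with
$\eta_j^*\cdot\nabla$ combine to $-\int g\int_\Omega d_j^*\,X_j\cdot U\,\mathrm dx\ds$.
Viscosity and transport in $s$ have a favorable sign. Every remaining term is at most
$Cy$, since $H^2\subset L^\infty$ and $\int g(1+s)^2\ds<\infty$. Thus $y'\le Cy$, which
proves (i).

For two truncated solutions with $R<R'$, the same computation has one more source,
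namely $J_{R'}-J_R$ applied to $(f,h,\dv h)$ evaluated at $(u^R,\eta^R)$. These functions
are bounded in $H^1\times H^1_g\times H^1_g$ by \eqref{fh} and \eqref{divfh}. On the support
of the symbol we have $|\xi|\ge R/(1+T)$. Hence $y'\le Cy+CR^{-2}$, and the approximations
form a Cauchy family. By interpolation they converge in $H^{N-1}\times H^{N-1}_g$, which
suffices to pass to the limit in the equations.
\end{proof}

\section{Global solvability and stability}\label{S:global}
\begin{theorem}\label{T:Lodge}
For every integer $N\ge3$ there is $\gamma=\gamma(N)$ with the following property. Let
Assumption~\ref{A} hold. Let $u_0\in H^N$ be divergence free, and let
$\eta_0,\dv\eta_{0,j}\in H^N_g$ for $j=1,2,3$. If $\cE_N(0)\le P^{-\gamma}$, then problem
\eqref{sys}--\eqref{fh} has a unique global solution, and
\begin{equation}\label{main}
\sup_{t\ge0}\cE_N(t)+\int_0^\infty\cG_N(t)\,\mathrm dt\le P^\gamma\cE_N(0).
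\end{equation}
\end{theorem}
\begin{proof}
Consider a truncated solution. By Proposition~\ref{P:lyap} and Lemma~\ref{L:nonlin}, there
is $\gamma_1=\gamma_1(N)$ such that
\begin{equation}\label{absorb}
|\cR_N|\le\tfrac\delta2\cD_N,\qquad\text{and hence}\qquad\cL_N'+\tfrac\delta2\cD_N\le0,
\end{equation}
as long as $\cL_N\le P^{-\gamma_1}$. For large $\gamma$ we have $\cL_N(0)<P^{-\gamma_1}$.
By continuity, $\cL_N$ is then nonincreasing and \eqref{absorb} persists. The truncated
solution is therefore global, and integrating \eqref{absorb} gives \eqref{main} uniformly
in $R$. Proposition~\ref{P:diff} provides the limit and its uniqueness. Estimate
\eqref{main} passes to the limit by weak lower semicontinuity.
\end{proof}

We now turn to the Oldroyd-B system. The initial stress need not come from a flow history.

\begin{theorem}\label{T:OB}
For every integer $N\ge3$ there is $\gamma=\gamma(N)$ with the following property. Let
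$\Rey>0$, $\We>0$ and $0\le\beta<1$, and define $P$ by \eqref{POB}. Let $u_0$ be divergence
free, let $c_0$ be symmetric, and assume that
\[
\varepsilon:=\Rey^{1/2}\|u_0\|_N+\|c_0-\bar c\|_{N+1}\le P^{-\gamma}.
\]
Then \eqref{OB} has a global solution $(v,c)=(Bx+u,c)$ with data $(Bx+u_0,c_0)$. It is
unique among solutions with $u,c-\bar c\in L^\infty_{\rm loc}([0,\infty);H^3)$. The matrix
$c$ remains positive definite, and
\begin{equation}\label{mainOB}
\sup_{t\ge0}\big(\Rey\|u\|_N^2+\|c-\bar c\|_N^2\big)
+\int_0^\infty\big(\|\nabla u\|_{N-1}^2+\|c-\bar c\|_N^2\big)\,\mathrm dt\le P^\gamma\varepsilon^2 .
\end{equation}
\end{theorem}
\begin{proof}
Let $\Sigma=\bar c^{-1/2}(c_0-\bar c)\bar c^{-1/2}$. Using the binomial series in the algebra
$H^{N+1}$, we define
\[
I+E=\bar c^{1/2}(I+\Sigma)^{1/2}\bar c^{-1/2},\qquad\eta_0(x,s)=E(x)\bar F(s).
\]
Then $(I+E)\bar c(I+E)^T=c_0$. The history $\bar F+\eta_0=(I+E)\bar F$ thus produces $c_0$
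in \eqref{OBkernel}. Since $\frac12I\le\bar c$ and $|\bar c|\lesssim1$, we have
$\|E\|_{N+1}\lesssim\varepsilon$, and so $\cE_N(0)\lesssim\varepsilon^2$.

Theorem~\ref{T:Lodge} gives a global solution $(u,\eta)$, and \eqref{OBkernel} turns it into
a solution of \eqref{OB} with
\begin{equation}\label{ceta}
c-\bar c=\frac{\We}{1-\beta}\int g\,(\bar F\eta^T+\eta\bar F^T+\eta\eta^T)\ds .
\end{equation}
Hence $\|c-\bar c\|_N\lesssim\|\eta\|_{N,g}$, and \eqref{mainOB} follows from \eqref{main}.
For large $\gamma$ we also get $c\ge\frac14I$.

Let $(u^*,c^*)$ be another solution in the stated class. We solve the linear transport
equation for $\eta^*$ with velocity $Bx+u^*$ and data $\eta_0$. Since
$u^*\in L^\infty_{\rm loc}H^3$, both $\eta^*$ and the transported quantity $d^*$ lie in
$L^\infty_{\rm loc}H^2_g$. The tensor associated with $\eta^*$ by \eqref{OBkernel} solves the
same linear transport problem as $c^*$, so the two coincide. Thus $(u^*,\eta^*)$ solves
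\eqref{sys}--\eqref{fh}, and Proposition~\ref{P:diff} applies.
\end{proof}

\begin{remark}[On the parameters]
For fixed $\beta\in(0,1)$, Theorem~\ref{T:OB} gives stability under perturbations of size
$\We^{-\gamma'}$ as $\We\to\infty$, uniformly in $0<\Rey\le1$, for some $\gamma'=\gamma'(N)$.
It therefore covers the purely elastic regime. Planar perturbations are included as a
special case.
\end{remark}

\section{Decay rates}\label{S:decay}
Poincar\'e's inequality fails only for perturbations that depend on $x_2$ alone. These
decay diffusively, while the rest decays exponentially.

\begin{theorem}\label{T:decay}
After increasing $\gamma(N)$, the solution from Theorem~\ref{T:Lodge} satisfies
\begin{equation}\label{dec1}
\cG_N(t)\le C(1+t)^{-1}\cE_N(0),\qquad C=C(N,P,\rho).
\end{equation}
If $N\ge4$, it also satisfies
\begin{equation}\label{dec2}
\rho\|u_{\ne}(t)\|_{N-1}^2+\|\eta_{\ne}(t)\|_{N-1,g}^2\le P^\gamma e^{-\delta t/6}\cE_N(0),
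\qquad\delta=\tfrac18P^{-36}.
\end{equation}
In Theorem~\ref{T:OB}, the same bounds hold for $\|\nabla u\|_{N-1}^2+\|c-\bar c\|_N^2$ and
$\Rey\|u_{\ne}\|_{N-1}^2+\|(c-\bar c)_{\ne}\|_{N-1}^2$, respectively, with
$\varepsilon^2$ in place of $\cE_N(0)$.
\end{theorem}
\begin{proof}
It suffices to prove the bounds for the truncated solutions, uniformly in $R$. We omit
the index $N$.

\emph{Step 1: low frequencies.} In Steps 1 and 2, constants may depend on $N$, $P$ and
$\rho$. The subscripts lo and hi refer to integration over $|\xi|<1$ and $|\xi|\ge1$. By
\eqref{low}, we have $u_2=(u_2)_{\ne}$ and, for $|\xi|<1$,
\[
\hat f=i\xi_2\hat S,\quad S=\int g\,\eta_{2j}\eta_j\ds-\rho\,u_2u_{\ne},\qquad
\hat h_j=\widehat{\eta_j\cdot\nabla u}-i\xi_2\widehat{u_2\eta_j}.
\]
Put $\sigma^2=|\hat S|^2+[\hat h]^2$. Since $\|u_{\ne}\|_N\le C\|\nabla u\|_{N-1}$, and by
\eqref{Qb} and \eqref{dlow},
\begin{equation}\label{sigma}
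\int_{|\xi|<1}\sigma^2\dxi\le C\cG^2,\qquad|\fn|\le C\sigma\fd_*^{1/2}\quad\text{for }|\xi|<1 .
\end{equation}
These frequencies do not move, and $\lambda=0$ on them. Hence \eqref{mode} and \eqref{ld} give
$\partial_t\ell+\frac\delta3|\xi|^2\ell\le C\sigma^2$. Define
\[
\Phi(t)=\frac{\cE(0)}{1+t}+\int_0^t\frac{\cG(\tau)^2}{1+t-\tau}\,\mathrm d\tau .
\]
As $|\xi|^2e^{-\delta|\xi|^2t/3}\le C/(1+t)$ for $|\xi|<1$, we obtain
$\int_{|\xi|<1}|\xi|^2|\hat u|^2\dxi\le C\Phi$. The second equation in \eqref{modes} yields
\[
\partial_t[\hat\eta]^2+\frac1{2P}[\hat\eta]^2\le C\big(|\xi|^2|\hat u|^2+\sigma^2\big).
\]
The convolution of $\Phi$ or of $\cG^2$ with a decaying exponential is at most $C\Phi$.
Since $[\hat d]\le[\hat\eta]$ for $|\xi|<1$, we conclude that $\cD_{\rm lo}\le C\Phi$.

\emph{Step 2: high frequencies.} By \eqref{absorb} and \eqref{sigma},
\[
\cR_{\rm hi}=\cR-\cR_{\rm lo}\le\tfrac\delta2\cD_{\rm hi}+C(\cD_{\rm lo}+\cG^2).
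\]
Proposition~\ref{P:lyap} and $\cL_{\rm hi}\le3\cD_{\rm hi}$ then give
$\cL_{\rm hi}'+\frac\delta6\cL_{\rm hi}\le C(\Phi+\cG^2)$. Therefore
$\cG\le C(\cL_{\rm hi}+\cD_{\rm lo})\le C\Phi$. Using $1+t\le(1+t-\tau)(1+\tau)$, we arrive at
\[
(1+t)\cG(t)\le C\cE(0)+C\int_0^t(1+\tau)\cG(\tau)\cdot\cG(\tau)\,\mathrm d\tau .
\]
Gronwall's inequality and \eqref{main} prove \eqref{dec1}.

\emph{Step 3: exponential decay.} Let $N\ge4$, and let a tilde denote application of
$\partial_1$ or $\partial_3$. These derivatives commute with $D_t$, so $(\tilde u,\tilde\eta)$
solves \eqref{sys} with the sources $\tilde f,\tilde h$. We write
$\tilde\cE,\tilde\cG,\tilde\cL,\tilde\cD,\tilde\cR$ for its functionals of order $n=N-1\ge3$.
Its spectrum lies in $|\xi|\ge1$. Hence $\tilde\cL\le3\tilde\cD$ and
$\|\tilde u\|_n\lesssim\tilde\cG^{1/2}$.

We follow the proof of Lemma~\ref{L:nonlin}. By Leibniz's rule and the algebra property,
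\[
\|\dv\tilde f\|_{n-1}+\|\tilde f\|_{n-1}+\rho\|\tilde h\|_{n-1,g}\lesssim\cE^{1/2}\tilde\cG^{1/2},
\]
which takes care of the pressure and the cross term. Among the principal terms, the pair
$\dv(\eta_j\tilde\eta_{ij})$, $\eta_j\cdot\nabla\tilde u_i$ is estimated by \eqref{c2}, and
$\rho u\cdot\nabla\tilde u$ by \eqref{c1}. Both contribute $\lesssim\cE^{1/2}\tilde\cG$. By
\eqref{c1}, the terms $u\cdot\nabla\tilde\eta$ and $u\cdot\nabla\tilde d$ contribute
$\lesssim(\cG\tilde\cE\tilde\cG)^{1/2}$. The remaining terms are
\[
\tilde\eta_j\cdot\nabla\eta_j,\quad\tilde d_j\eta_j,\quad\rho\tilde u\cdot\nabla u,\quad
\tilde u\cdot\nabla\eta_j,\quad\tilde u\cdot\nabla d_j,\quad\tilde\eta_j\cdot\nabla u .
\]
They are estimated directly in $H^n$, because $n+1=N$. The first five contribute
$\lesssim\cE^{1/2}\tilde\cG$, and the last $\lesssim(\cG\tilde\cE\tilde\cG)^{1/2}$. Altogether,
\[
\tilde\cL'+\delta\tilde\cD\lesssim\cE^{1/2}\tilde\cG+(\cG\tilde\cE\tilde\cG)^{1/2}.
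\]
For large $\gamma$, the smallness of $\cE$ and Young's inequality give
$\tilde\cL'+\frac\delta6\tilde\cL\lesssim\cG\tilde\cL$. By \eqref{main} and Gronwall's inequality,
$\tilde\cE(t)\lesssim e^{-\delta t/6}\cE(0)$. Since
$\|\varphi_{\ne}\|_n\le\|\partial_1\varphi\|_n+\|\partial_3\varphi\|_n$, this proves \eqref{dec2}.

The statement for $c$ follows from \eqref{ceta} and its derivatives in $x_1$ and $x_3$.
\end{proof}

\begin{remark}[On optimality]
The factor $P^\gamma$ in \eqref{mainOB} cannot be replaced by a constant independent of $\We$.
This is shown by pure stress modes of the kind found in \cite{DES,R09}. Take a small
$\chi\in C_c^\infty(\T\times\R)$ with $\partial_1\chi\not\equiv0$. Let $\Sigma_0$ be the
symmetric matrix whose only nonzero entries are $(\Sigma_0)_{11}=\partial_2^2\chi$,
$(\Sigma_0)_{22}=\partial_1^2\chi$ and
$(\Sigma_0)_{12}=(\Sigma_0)_{21}=-\partial_1\partial_2\chi$. Then $\dv\Sigma_0=0$, and
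\[
v=Bx,\qquad c=\bar c+e^{-t/\We}\,\bar F(t)\,\Sigma_0\big(\bar F(t)^{-1}x\big)\,\bar F(t)^T
\]
solves \eqref{OB} exactly. For large $\We$, the $L^2$ norm of $c-\bar c$ has grown by a factor
of order $\We^2$ at time $t=\We$.

We have not tried to optimize $\gamma$, and we do not claim that perturbations above our
threshold are unstable. The sharp threshold is left open. So is the problem with no-slip
walls, where the decomposition into sheared frequencies is unavailable.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BGM} J. Bedrossian, P. Germain, N. Masmoudi, \emph{On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017).
\bibitem{Chupin} L. Chupin, \emph{Global existence results for some viscoelastic models with an integral constitutive law}, SIAM J. Math. Anal. 46 (2014).
\bibitem{Daf} C. M. Dafermos, \emph{Asymptotic stability in viscoelasticity}, Arch. Rational Mech. Anal. 37 (1970).
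\bibitem{DES} C. R. Doering, B. Eckhardt, J. Schumacher, \emph{Failure of energy stability in Oldroyd-B fluids at arbitrarily low Reynolds numbers}, J. Non-Newtonian Fluid Mech. 135 (2006).
\bibitem{DPT} M. Dostal\'ik, V. Pr\r{u}\v{s}a, K. T\r{u}ma, \emph{Finite amplitude stability of internal steady flows of the Giesekus viscoelastic rate-type fluid}, Entropy 21 (2019).
\bibitem{GL} V. A. Gorodtsov, A. I. Leonov, \emph{On a linear instability of a plane parallel Couette flow of viscoelastic fluid}, J. Appl. Math. Mech. 31 (1967).
\bibitem{GrSt} A. Groisman, V. Steinberg, \emph{Elastic turbulence in a polymer solution flow}, Nature 405 (2000).
\bibitem{GS1} C. Guillop\'e, J.-C. Saut, \emph{Existence results for the flow of viscoelastic fluids with a differential constitutive law}, Nonlinear Anal. 15 (1990).
\bibitem{GS2} C. Guillop\'e, J.-C. Saut, \emph{Global existence and one-dimensional nonlinear stability of shearing motions of viscoelastic fluids of Oldroyd type}, RAIRO Mod\'el. Math. Anal. Num\'er. 24 (1990).
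\bibitem{Joseph} D. D. Joseph, \emph{Stability of Fluid Motions I}, Springer, 1976.
\bibitem{JK} M. R. Jovanovi\'c, S. Kumar, \emph{Transient growth without inertia}, Phys. Fluids 22 (2010).
\bibitem{Kelvin} Lord Kelvin, \emph{Stability of fluid motion: rectilinear motion of viscous fluid between two parallel planes}, Philos. Mag. 24 (1887).
\bibitem{Kim} J. U. Kim, \emph{Global smooth solutions of the equations of motion of a nonlinear fluid with fading memory}, Arch. Rational Mech. Anal. 79 (1982).
\bibitem{Lodge} A. S. Lodge, \emph{Elastic Liquids}, Academic Press, 1964.
\bibitem{MvS} A. N. Morozov, W. van Saarloos, \emph{Subcritical finite-amplitude solutions for plane Couette flow of viscoelastic fluids}, Phys. Rev. Lett. 95 (2005).
\bibitem{NS} V. Nikoli\'c, B. Said-Houari, \emph{Mathematical analysis of memory effects and thermal relaxation in nonlinear sound waves on unbounded domains}, J. Differential Equations 273 (2021).
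\bibitem{Pan} L. Pan, A. Morozov, C. Wagner, P. E. Arratia, \emph{Nonlinear elastic instability in channel flows at low Reynolds numbers}, Phys. Rev. Lett. 110 (2013).
\bibitem{R92} M. Renardy, \emph{A rigorous stability proof for plane Couette flow of an upper convected Maxwell fluid at zero Reynolds number}, Eur. J. Mech. B Fluids 11 (1992).
\bibitem{R09} M. Renardy, \emph{Stress modes in linear stability of viscoelastic flows}, J. Non-Newtonian Fluid Mech. 159 (2009).
\bibitem{RHN} M. Renardy, W. J. Hrusa, J. A. Nohel, \emph{Mathematical Problems in Viscoelasticity}, Longman, 1987.
\bibitem{RR} M. Renardy, Y. Renardy, \emph{Linear stability of plane Couette flow of an upper convected Maxwell fluid}, J. Non-Newtonian Fluid Mech. 22 (1986).
\bibitem{RT} M. Renardy, B. Thomases, \emph{A mathematician's perspective on the Oldroyd B model: progress and future challenges}, J. Non-Newtonian Fluid Mech. 293 (2021).
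\bibitem{SK} Y. Shizuta, S. Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985).
\bibitem{WZ} D. Wei, Z. Zhang, \emph{Transition threshold for the 3D Couette flow in Sobolev space}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{WRR} H. J. Wilson, M. Renardy, Y. Renardy, \emph{Structure of the spectrum in zero Reynolds number shear flow of the UCM and Oldroyd-B liquids}, J. Non-Newtonian Fluid Mech. 80 (1999).
\bibitem{Zil} C. Zillinger, \emph{Linear inviscid damping for monotone shear flows}, Trans. Amer. Math. Soc. 369 (2017).
\end{thebibliography}
\end{document}
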